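\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{commutator_thm}{Commutator Theorem~\ref{commutator_theorem}}
\newtheorem*{length_thm}{Length Theorem~\ref{length_theorem}}
\newtheorem*{involution_thm}{Involution Theorem~\ref{involution_theorem}}
\newtheorem*{line_thm}{Line Theorem~\ref{line_theorem}}
\newtheorem*{sphere_thm}{Sphere Theorem~\ref{sphere_theorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\Diff{\textnormal{Diff}}
\newcommand\PSL{\textnormal{PSL}}
\newcommand\rot{\textnormal{rot}}
\newcommand\cl{\textnormal{cl}}
\newcommand\tG{\widetilde G}

\begin{document}

\title{Close returns and commutators of diffeomorphisms}
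\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every orientation-preserving smooth diffeomorphism of the circle is
a single commutator of such diffeomorphisms. More precisely, we compute the
commutator length of every lift to the line whose rotation number is not an odd
integer. The same method shows that every diffeomorphism of a sphere which is
isotopic to the identity is a commutator, and that the elements of Thompson's
group $T$ which are not commutators are exactly the involutions.
\end{abstract}

\maketitle

\section{Introduction}

This paper settles the analogue of Ore's conjecture for the diffeomorphism groups
of the circle, the spheres and the Euclidean spaces. The proof starts from a finite
configuration of points, and solves the commutator equation exactly by two
perturbations supported near these points.

\subsection{Ore's problem for diffeomorphisms}

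The {\em commutator length} $\cl(f)$ of an element of a perfect group is the least
number of commutators with product $f$. Its supremum is the {\em commutator width}
of the group. Ore \cite{Ore} conjectured that nonabelian finite simple groups have
width one, and this was proved in \cite{LOST}.

The identity components of groups of compactly supported smooth diffeomorphisms of
connected manifolds are also simple \cite{Thurston}, and one can ask the same
question about them. The answer is negative for closed orientable surfaces of
positive genus, where the width is infinite \cite{BHW}. In the most basic cases the
width was known to be small. Herman's linearization theorem \cite{Herman} gives the
upper bound $2$ for the circle. Burago--Ivanov--Polterovich \cite{BIP} and Tsuboi
\cite{Tsuboi_uniform} obtained the bound $2$ for $\R^n$, and bounds of at most $4$
for $S^n$. The bound $2$ also holds for the commutator subgroup of Thompson's group
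$F$ \cite{DV,GG}. To our knowledge, the exact value had not been found in any of
these cases.

For {\em homeomorphisms} the width is known to be one, by Eisenbud--Hirsch--Neumann
\cite{EHN} for the circle and by Tsuboi \cite{Tsuboi_one} for spheres. Those proofs
build conjugacies by infinite repetition, which destroys differentiability. The
difficulty is a real one. To say that $f$ is a commutator is to say that $f=ab$ with
$a$ conjugate to $b^{-1}$. Smooth conjugacy classes have infinite dimensional
moduli, and all of them must be made to agree.

\subsection{The method of perturbation}

Our approach has parallels in the work of Calegari--Walker \cite{CW} on extremal rotation
numbers of words. They record the cyclic order of finitely many orbit points, and
treat the generators as freely adjustable elsewhere. They use this freedom in two
ways. One is to push generators towards step maps, which is how extremal values are
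reached. The other, their {\em interval game}, is to alter a generator on a short
interval at a close return of an orbit, chosen so that the side effects of the
alteration do no harm. Their ideas have since been applied to rigidity of surface
group actions \cite{Mann} and have inspired work on boundary slopes of
foliations \cite{MZ}.

We use the first device, and a perturbation resembling the second, to prescribe the value of a word rather than its rotation
number. Approximate step maps give a factorization of $f$ in the optimal range of
rotation numbers. At a close return of an orbit of $f$ we can then attach an
{\em arbitrary} diffeomorphism of an interval to one factor, together with a fixed
amount of padding. The only side effect is to conjugate $f$. We never compute any
moduli. Instead we arrange that each of $a$ and $b^{-1}$ contains a small copy of the
main part of the other.

Two algebraic lemmas, recalled in \S~\ref{displacement_subsection}, are borrowed from
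the proofs of the upper bounds above. The perturbation argument of
\S~\ref{perturbation_section} is new.

\subsection{Statement of results}

In dimension $n$ we let $r$ be a positive integer or $\infty$, with $r\ne n+1$. This
is the range in which Mather and Thurston proved perfectness.
\S~\ref{basic_section} fixes notation, and \S~\ref{perturbation_section} contains
the main construction. In \S~\ref{length_section} we draw the consequences.

\begin{commutator_thm}
Every element of $\Diff^r_+(S^1)$ is a commutator in $\Diff^r_+(S^1)$.
\end{commutator_thm}

This follows from a statement about the group $\Diff^r_+(S^1)^\sim$ of lifts to $\R$.
We write $\rot$ for the real-valued rotation number of a lift.

\begin{length_thm}
Let $g\ge1$. Every $f\in\Diff^r_+(S^1)^\sim$ with $|\rot(f)|<2g-1$ is a product of $g$
commutators. Hence if $f\ne1$ and $\rot(f)$ is not an odd integer, then
$$\cl(f)=\bigl\lceil (|\rot(f)|+1)/2\bigr\rceil.$$
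\end{length_thm}

Equivalently, on the product of a circle with a one-holed surface of genus $g$, every
boundary holonomy satisfying the strict Milnor--Wood inequality is realized by a
$C^r$ foliation transverse to the circles. At odd integers the topological criterion of
\cite{EHN} fails for smooth maps (Example~\ref{odd_example}), and there we determine
$\cl$ only to within $1$.

The construction applies equally to Thompson's group $T$, where it leaves out one
class of elements. This class turns out to be a true exception.

\begin{involution_thm}
An element of $T$ is a commutator if and only if it does not have order $2$. The
commutator width of $T$ is exactly $2$.
\end{involution_thm}

There is no such exception on the line.

\begin{line_thm}
The groups $\Diff^r_c(\R)$ and $[F,F]$ have commutator width one.
\end{line_thm}

In higher dimensions the constraints coming from cyclic order disappear, and the
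appendix proves the following. The subscript $0$ denotes the diffeomorphisms joined to
the identity by a compactly supported isotopy.

\begin{sphere_thm}
For $n\ge2$, the groups $\Diff^r(S^n)_0$ and $\Diff^r_c(\R^n)_0$ have commutator
width one.
\end{sphere_thm}

\section{Basic definitions and properties}\label{basic_section}

Groups act on the left, and $[a,b]=aba^{-1}b^{-1}$. The set of products of $g$
commutators is closed under conjugation and inversion.

Let $S^1=\R/\Z$. Until the appendix, $G$ is either $\Diff^r_+(S^1)$ with $r\ne2$, or
the group $T$ of piecewise linear homeomorphisms which preserve the dyadic rationals,
have dyadic breakpoints, and have powers of $2$ as slopes. We write $\tG$ for the group
of lifts to $\R$, and $z\in\tG$ for the central translation $x\mapsto x+1$.

\subsection{Intervals and pieces}

Call a point {\em admissible} if it is dyadic when $G=T$; otherwise all points are
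admissible. An {\em interval} is a compact interval with distinct admissible endpoints
and length less than $1$. We identify it with its image in $S^1$, and disjointness
always refers to these images. Let $G_I$ be the group of elements of $G$ with compact
support in the interior of $I$. We regard it as a subgroup of $\tG$ by taking the lifts
with fixed points. It is isomorphic to $\Diff^r_c(\R)$ or to $[F,F]$.

\begin{proposition}\label{properties}
The group $G$ has the following properties.
\begin{enumerate}
\item $\tG$ acts transitively on intervals.
\item (Interpolation.) Let $I_1,\dots,I_k$ be disjoint intervals and let
$g_1,\dots,g_k\in\tG$. If the partial map equal to $g_j$ on $I_j+\Z$ is strictly
increasing, then it extends to an element of $\tG$.
\item Each $G_I$ is perfect.
\end{enumerate}
\end{proposition}

The first two properties are elementary. The third is due to Mather \cite{Mather} and
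Thurston \cite{Thurston} for diffeomorphisms; for $T$ see \cite{CFP}. By (1) and (2),
$G_I$ acts transitively on the intervals in the interior of $I$.

\begin{definition}
A {\em piece} is a pair $(x,I)$ with $x\in G_I$. A {\em copy} of it is a piece
$(gxg^{-1},g(I))$ with $g\in G$. A {\em juxtaposition} of a list of pieces is a product
of copies of them whose intervals are disjoint and occur in the listed cyclic order. It
is a juxtaposition {\em in $J$} if these intervals lie in the interior of $J$, in the
listed order from left to right.
\end{definition}

\begin{lemma}\label{juxtaposition_lemma}
Two juxtapositions of the same list are conjugate in $\tG$. Two juxtapositions of the
same list in $J$ are conjugate in $G_J$.
\end{lemma}
\begin{proof}
Corresponding copies are related by elements of $G$. The orders agree, so interpolation
combines these elements into one. In the second case we also prescribe the identity on
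an interval which contains the closure of $S^1\setminus J$ in its interior.
\end{proof}

\subsection{Rotation number and Euler number}

See \cite{Ghys_circle} for background. We recall that for an integer $m$ one has
$\rot(f)=m$ exactly when $f(x)-x=m$ for some $x$. If $m<\rot(f)<m+1$, then
$m<f(x)-x<m+1$ for all $x$. The next three theorems are used only for lower bounds and
for Example~\ref{odd_example}.

\begin{theorem}[Wood, Eisenbud--Hirsch--Neumann \cite{Wood,EHN}]\label{EHN_theorem}
In the group of lifts of orientation-preserving circle homeomorphisms, $f$ is a product
of $g\ge1$ commutators if and only if $|f(x)-x|<2g-1$ for some $x$. In this case
$|\rot(f)|\le2g-1$.
\end{theorem}

\begin{theorem}[Ghys \cite{Ghys_rigidity}]\label{Ghys_theorem}
Let the fundamental group of a closed oriented surface of genus $h\ge2$ act on $S^1$ by
orientation-preserving $C^3$ diffeomorphisms, with Euler number $\pm(2h-2)$. Then the
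action is conjugate to that of a cocompact Fuchsian group.
\end{theorem}

\begin{theorem}[Ghys--Sergiescu \cite{GS}]\label{GS_theorem}
The standard action of $T$ on $S^1$ is semiconjugate to a $C^\infty$ action with an
invariant Cantor set.
\end{theorem}

\subsection{Displacement}\label{displacement_subsection}

The following two lemmas are known \cite{BIP,DV,GG,Tsuboi_uniform}. We include proofs
because we need their exact form.

\begin{lemma}[telescoping]\label{telescope}
Let $\varphi\in\tG$, and let $W$ be an interval such that
$W,\varphi(W),\dots,\varphi^k(W)$ are disjoint. If $g_0,\dots,g_k\in G_W$ satisfy
$g_k\cdots g_1g_0=1$, then
$$\prod_{j=0}^k\varphi^jg_j\varphi^{-j}=[h,\varphi],\qquad\text{where}\quad
h=\prod_{j=0}^{k-1}\varphi^j(g_j\cdots g_0)\varphi^{-j}.$$
In particular, multiplying $\varphi$ on the left by this product gives $h\varphi h^{-1}$.
\end{lemma}
\begin{proof}
Put $p_j=g_j\cdots g_0$ and $p_{-1}=1$, so that $p_k=1$. The element
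$h\cdot\varphi h^{-1}\varphi^{-1}$ is supported in the union of the $\varphi^j(W)$. On
$\varphi^j(W)$ it equals $\varphi^jp_jp_{j-1}^{-1}\varphi^{-j}=\varphi^jg_j\varphi^{-j}$.
\end{proof}

Call $t\in G_I$ a {\em shift} if there is an interval $W$ in the interior of $I$ such that
$W,t(W),t^2(W),\dots$ are disjoint and occur from left to right. Any element which moves
some point to the right is a shift.

\begin{lemma}[six conjugates]\label{six_lemma}
Let $t\in G_I$ be a shift. Every $x\in G_I$ is a product $t_1t_2\cdots t_6$, where $t_j$ is
conjugate in $G_I$ to $t$ for odd $j$ and to $t^{-1}$ for even $j$.
\end{lemma}
\begin{proof}
After conjugating in $G_I$ we may assume $x\in G_W$. Write $x=[a_1,b_1]\cdots[a_k,b_k]$ in
$G_W$, and put $A=\prod_{j=1}^kt^ja_jt^{-j}$ and $B=\prod_{j=1}^kt^jb_jt^{-j}$.
Lemma~\ref{telescope}, with $g_0=x$ and $g_j=[a_j,b_j]^{-1}$, gives $x=[h,t][A,B]$ for some
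$h\in G_I$.

Both $A$ and $B$ lie in $G_{W'}$ for an interval $W'$ in the interior of $I$. Some conjugate
$t'$ of $t$ in $G_I$ moves $W'$ off itself. Then $t'A^{-1}t'^{-1}$ commutes with $A$ and $B$,
so $[A,B]=[[A,t'],B]$. Therefore
$$x=[h,t]\cdot[A,t']\cdot B[A,t']^{-1}B^{-1}.$$
Each of these three factors is a conjugate of $t$ times a conjugate of $t^{-1}$.
\end{proof}

\section{Close returns}\label{perturbation_section}

Fix an integer $g\ge1$. In this section we isolate a finite configuration of points which
forces an element of $\tG$ to be a product of $g$ commutators, and we find out when the
configuration exists.

\subsection{Step maps}

A map with a fixed point can still move a given point by almost $1$, if it is close to one
of the step maps of \cite{CW}. We first check that nothing is lost by asking such maps to
pair up into commutators.

\begin{lemma}\label{step_lemma}
Let $m\ge1$, and let $y,p\in\R$ be admissible with $|p-y|<2m$. Then $C(y)=p$ for some product
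$C$ of $m$ commutators in $\tG$.
\end{lemma}
\begin{proof}
By subdividing, we may assume $m=1$. Choose an admissible $y'$ at distance less than $1$ from
both $y$ and $p$. Interpolation gives a piece $(e_1,I_1)$ with $y,y'\in I_1$ and $e_1(y)=y'$,
and a piece $(e_2,I_2)$ with $y',p\in I_2$ and $e_2(y')=p$.

Let $e_1'$ be the product of $e_1$ with a copy of $(e_2^{-1},I_2)$ disjoint from $I_1$. Let
$e_2'$ be the product of $e_2$ with a copy of $(e_1^{-1},I_1)$ disjoint from $I_2$. By
Lemma~\ref{juxtaposition_lemma}, $e_2'$ is conjugate to $e_1'^{-1}$. So $e_2'e_1'$ is a
commutator, and it takes $y$ to $p$.
\end{proof}

\subsection{Return intervals}

\begin{definition}
An interval $\Lambda=[x,x']\subset\R$ is a {\em return interval} for $f\in\tG$ if its interior
contains two distinct points of one orbit of $f$ in $S^1$, and
$$x<f(x),\qquad f(x')<x+2g-1.$$
An element $f\ne1$ is {\em exceptional} if $f^q=z^{\pm((2g-1)q-1)}$ for some integer $q\ge1$.
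Both notions depend on $g$.
\end{definition}

\begin{lemma}\label{return_lemma}
Suppose that $|\rot(f)|<2g-1$, and that $f$ is neither exceptional nor a power of $z$. Then $f$
or $f^{-1}$ has a return interval.
\end{lemma}
\begin{proof}
The inequalities in the definition are open conditions. So it is enough to find lifts
$x<x'<x+1$ of points of one orbit which satisfy them; we then enlarge $[x,x']$ slightly.

Suppose that $f$ has an infinite orbit in $S^1$, and let $y$ be an accumulation point of its
preimage in $\R$. We claim that $|f^{\pm1}(y)-y|<2g-1$. If $\rot(f)$ is not an integer, this holds
at every point. If it is an integer, then the image of $y$ in $S^1$ is fixed, and
$f(y)-y=\rot(f)$. This proves the claim. No point of the orbit is fixed. So after possibly
inverting $f$, there are distinct lifts $x_j\to y$ of points of the orbit with $f(x_j)>x_j$. Any
two of them which are close enough to $y$ will do.

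Otherwise $f$ acts on $S^1$ with finite order $q\ge2$. After possibly inverting $f$, we have
$0<\rot(f)=2g-1-m/q$ for a positive integer $m$. Since $f$ is not exceptional, $m\ge2$. List the
preimage of an orbit in increasing order as $x_j$, $j\in\Z$. Then $x_{j+q}=x_j+1$ and
$f(x_j)=x_{j-m}+2g-1$. Hence $f(x_0)>x_0$, and
$$f(x_1)\le x_{-1}+2g-1<x_0+2g-1.$$
So we can take $x=x_0$ and $x'=x_1$.
\end{proof}

\subsection{Padding}

For a shift $t\in G_I$, let $\mathbf t$ denote the list of six pieces
$t,t^{-1},t,t^{-1},t,t^{-1}$, each with interval $I$. The next lemma says that commutators with
$t$ produce every piece, up to this padding. It is essential that the padding does not depend on
the piece.

\begin{lemma}\label{padding_lemma}
For every piece $(x,I')$ there is $h\in G_I$ such that $[h,t]^{-1}$ is a juxtaposition in $I$ of
the list $(x,I'),\mathbf t$.
\end{lemma}
\begin{proof}
Replacing the piece by a copy, we may assume $I'=I$. Write $x^{-1}=t_1\cdots t_6$ as in
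Lemma~\ref{six_lemma}. Let $W$ be as in the definition of a shift, and choose $\gamma\in G$ with
$\gamma(I)=W$. Put $g_0=\gamma x^{-1}\gamma^{-1}$ and $g_j=\gamma t_j^{-1}\gamma^{-1}$ for
$1\le j\le6$. Then $g_6\cdots g_0=1$. By Lemma~\ref{telescope} there is $h\in G_I$ with
$[h,t]^{-1}=\prod_{j=0}^6t^jg_j^{-1}t^{-j}$. This is a juxtaposition of the required list on the
intervals $W,t(W),\dots,t^6(W)$.
\end{proof}

\subsection{Two perturbations}

\begin{proposition}\label{main_proposition}
If $f\in\tG$ has a return interval, then $f$ is a product of $g$ commutators in $\tG$.
\end{proposition}
\begin{proof}
Let $\Lambda=[x,x']$ be the return interval. Taking a small neighborhood of one of the two orbit
points, we find an interval $I_0$ and $k\ge1$ such that $I_0,f(I_0),\dots,f^k(I_0)$ are disjoint,
and both $I_0$ and $I_1:=f^k(I_0)$ lie in the interior of $\Lambda$ in $S^1$. Fix a shift
$t\in G_{I_0}$.

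\medskip
{\em Step 1: the finite configuration.}
The definition of a return interval gives
$$x'-(2g-2)<f^{-1}(x+1)<x+1.$$
Choose an admissible $p'\in(x',x+1)$ so close to $x+1$ that $y:=f^{-1}(p')$ satisfies
$x'-(2g-2)<y<p'$. If $g=1$, put $p=y$ and $C=1$. If $g\ge2$, choose an admissible $p\in(x',p')$
with $|p-y|<2g-2$, and use Lemma~\ref{step_lemma} to find a product $C$ of $g-1$ commutators with
$C(y)=p$. In both cases $f_1:=fC^{-1}$ takes $p$ to $p'$, and
$$x<x'<p<p'<x+1.$$

Let $J$ be an interval around $p$, so small that $J$ and $f_1(J)$ are disjoint and contained in
$(x',x+1)$. By interpolation there is $a_0\in\tG$ which equals $t$ on $\Lambda$ and $f_1$ on $J$.
It is the identity near $I_1$. So there is an interval $I^*$, disjoint from $I_1$ and containing
$I_0$ and $J$, with $a_0\in G_{I^*}$.

\medskip
{\em Step 2: the perturbation at $p$.}
Let $J'$ be an interval in the interior of $J$. Choose $u\in G_{J'}$ so that $u^{-1}$ is a
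juxtaposition in $J'$ of the list $\mathbf t,(a_0,I^*)$. Put
$$a=ua_0u^{-1},\qquad b=a^{-1}f_1,$$
so that $f=abC$. Note that $a$ still equals $t$ on $\Lambda$. We have
\begin{equation}\label{v_equation}
b=uv,\qquad\text{where}\quad v=(a_0^{-1}f_1)(f_1^{-1}u^{-1}f_1).
\end{equation}
Both factors of $v$ are the identity on $J$: the first by the choice of $a_0$, and the second
because $f_1(J)$ is disjoint from $J$. So $v\in G_{J^*}$ for an interval $J^*$ disjoint from $J'$.
Therefore $b^{-1}=v^{-1}u^{-1}$ is a juxtaposition of the list
\begin{equation}\label{list_equation}
(v^{-1},J^*),\quad\mathbf t,\quad(a_0,I^*).
\end{equation}

\medskip
{\em Step 3: the perturbation at the close return.}
By Lemma~\ref{padding_lemma} there is $h\in G_{I_0}$ such that, with $s=[h,t]$, the element
$s^{-1}$ is a juxtaposition in $I_0$ of the list $(v^{-1},J^*),\mathbf t$. Then
$s':=f^ks^{-1}f^{-k}$ is a juxtaposition of the same list in $I_1$.

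Apply Lemma~\ref{telescope} to $\varphi=f$ and $W=I_0$, with $g_0=s$, $g_k=s^{-1}$ and all other
$g_j$ trivial. It shows that $f$ is conjugate to
$$s'sf=(s'sa)\,b\,C.$$

The element $t^{-1}a$ is the identity on $I_0$, so it commutes with $h$. Hence
$$sa=hth^{-1}(t^{-1}a)=hah^{-1}=(hu)a_0(hu)^{-1}.$$
Since $hu\in G_{I^*}$, the piece $(sa,I^*)$ is a copy of $(a_0,I^*)$. The intervals $I_1$ and $I^*$
are disjoint, so $s'sa$ is also a juxtaposition of the list \eqref{list_equation}. By
Lemma~\ref{juxtaposition_lemma} it is conjugate to $b^{-1}$. Thus $(s'sa)b$ is a commutator, and a
conjugate of $f$ is a product of $g$ commutators.
\end{proof}

The choices are not circular. The element $u$ depends only on $t$ and $a_0$, the element $v$
depends on $u$, and $s$ depends on $v$. The last perturbation leaves $b$ untouched.

\begin{theorem}\label{general_theorem}
If $f\in\tG$ is not exceptional and $|\rot(f)|<2g-1$, then $f$ is a product of $g$ commutators
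in $\tG$.
\end{theorem}
\begin{proof}
If $f$ is not a power of $z$, combine Lemma~\ref{return_lemma} with
Proposition~\ref{main_proposition}. The case $f=1$ is trivial, and $z^{\pm(2g-2)}$ is exceptional
for $g\ge2$. So we may assume $f=z^m$ with $1\le m\le2g-3$.

By Lemma~\ref{step_lemma} there is a commutator $c$ with $c(0)=3/2$. Then $\rot(c)\ge1$, and
Theorem~\ref{EHN_theorem} gives $\rot(c)=1$. The element $fc^{-1}$ has integer rotation number
$m-1\in[0,2g-4]$ and is not a power of $z$. So it acts on $S^1$ with infinite order, and is not
exceptional for any genus. By the first case it is a product of $g-1$ commutators.
\end{proof}

\section{Commutator length}\label{length_section}

The exceptional elements come from hyperbolic geometry. Let $O(g,q)$ be the closed orientable
orbifold of genus $g$ with one cone point of order $q$. Its fundamental group and Euler
characteristic are
$$\Gamma(g,q)=\Bigl\langle a_1,b_1,\dots,a_g,b_g\;\Big|\;
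\Bigl(\prod_i[a_i,b_i]\Bigr)^q\Bigr\rangle,\qquad\chi=-(2g-1-1/q).$$
It is hyperbolic unless $g=q=1$. For an action of $\Gamma(g,q)$ on $S^1$, the Euler number is, up to
sign, the rotation number of $\prod_i[\tilde a_i,\tilde b_i]$, where the tildes denote arbitrary
lifts. It is multiplicative under finite covers, and equals $\pm\chi$ for a Fuchsian action.

\subsection{Diffeomorphisms}

\begin{theorem}[Length Theorem]\label{length_theorem}
Let $g\ge1$. Every $f\in\Diff^r_+(S^1)^\sim$ with $|\rot(f)|<2g-1$ is a product of $g$
commutators. Hence if $f\ne1$ and $\rot(f)$ is not an odd integer, then
$$\cl(f)=\bigl\lceil (|\rot(f)|+1)/2\bigr\rceil.$$
\end{theorem}
\begin{proof}
By Theorem~\ref{general_theorem} we may assume that $f^q=z^{(2g-1)q-1}$ with $(g,q)\ne(1,1)$. The
$C^r$ diffeomorphism $\frac1q\sum_{j=0}^{q-1}f^j$ commutes with $z$ and conjugates $f$ to the
translation by $2g-1-1/q$. So all solutions of this equation are conjugate. For a Fuchsian action of
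$\Gamma(g,q)$, either $\prod_i[\tilde a_i,\tilde b_i]$ or its inverse is a solution. This proves the
first statement. The formula follows from it and the lower bound in Theorem~\ref{EHN_theorem}.
\end{proof}

\begin{theorem}[Commutator Theorem]\label{commutator_theorem}
Every element of $\Diff^r_+(S^1)$ is a commutator in $\Diff^r_+(S^1)$.
\end{theorem}
\begin{proof}
Choose a lift $f$ with $|\rot(f)|\le1/2$, and apply Theorem~\ref{length_theorem} with $g=1$.
\end{proof}

If $|\rot(f)|=2g-1$, these results show that $\cl(f)$ is $g$ or $g+1$. The following consequence of
Ghys' theorem shows that the smooth and topological answers can then differ.

\begin{example}\label{odd_example}
Let $r\ge3$, let $\varphi$ be the time one map of the vector field $\sin(4\pi x)\,\partial_x$, and put
$f=z^{2g-1}\varphi$. By Theorem~\ref{EHN_theorem}, $f$ is a product of $g$ commutators of lifted
homeomorphisms. Suppose the same were true in $\Diff^r_+(S^1)^\sim$. Translation by $1/4$ conjugates
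$f$ to $f'=z^{2g-1}\varphi^{-1}$, and $ff'=z^{4g-2}$. We would obtain a $C^3$ action of the surface
group of genus $2g$ with Euler number $\pm(4g-2)$, whose image contains $\varphi$. But $\varphi$ has
exactly four fixed points in $S^1$, which contradicts Theorem~\ref{Ghys_theorem}. So $\cl(f)=g+1$.
\end{example}

\subsection{Thompson's group $T$}

\begin{proposition}\label{T_proposition}
Let $G=T$, and let $f\in\tG$ satisfy $|\rot(f)|<2g-1$. Then $f$ is a product of $g$ commutators if and
only if it is not exceptional.
\end{proposition}
\begin{proof}
One direction is Theorem~\ref{general_theorem}. Suppose an exceptional $f$ is a product of $g$
commutators. This gives a homomorphism $\Gamma(g,q)\to T$ with Euler number $\pm\chi$, where $O(g,q)$
is hyperbolic. Restrict it to a closed surface subgroup of finite index, and compose with the smooth
action of Theorem~\ref{GS_theorem}. Semiconjugacy preserves the Euler number, so
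Theorem~\ref{Ghys_theorem} applies, and every orbit of the resulting action is dense. This contradicts
the existence of an invariant Cantor set.
\end{proof}

\begin{theorem}[Involution Theorem]\label{involution_theorem}
An element of $T$ is a commutator if and only if it does not have order $2$. The commutator width of
$T$ is exactly $2$.
\end{theorem}
\begin{proof}
Choose a lift $f$ with $|\rot(f)|\le1/2$. It is exceptional for $g=1$ exactly when $f^2=z^{\pm1}$, that
is, when the given element has order $2$. So all other elements are commutators. If an involution were a
commutator, then so would be one of its lifts. By Theorem~\ref{EHN_theorem} this lift would have rotation
number $\pm1/2$, contrary to Proposition~\ref{T_proposition}.

Finally, $f$ is never exceptional for $g=2$, so every element is a product of two commutators. Rotation by
$1/2$ is an involution in $T$, so the width is $2$.
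\end{proof}

\subsection{The line}

On the line the two lists must agree in their linear order. This only requires some care in placing the
intervals.

\begin{theorem}[Line Theorem]\label{line_theorem}
The groups $\Diff^r_c(\R)$ and $[F,F]$ have commutator width one.
\end{theorem}
\begin{proof}
We work in $G_L$ for an interval $L$. Let $1\ne f\in G_L$. After possibly inverting $f$, we have $f(w)>w$
for some $w$. Let $I_1$ be a small interval around $w$, and put $I_0=f(I_1)$ and $J=f^2(I_1)$. Then
$I_1,I_0,J,f(J)$ are disjoint and occur from left to right. Fix a shift $t\in G_{I_0}$. Choose
$a_0\in G_L$ which equals $t$ on $I_0$ and to its left, and equals $f$ on $J$ and to its right.

Now carry out Steps 2 and 3 of the proof of Proposition~\ref{main_proposition}, with $C=1$, $f_1=f$ and
$s'=f^{-1}s^{-1}f$. In Step 3, apply Lemma~\ref{telescope} to $W=I_1$, with $g_0=s'$ and $g_1=s'^{-1}$.
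The interval $I^*$ can be chosen in the interior of $L$ and to the right of $I_1$. By
\eqref{v_equation}, $v$ is the identity on $J$ and to its right, so $J^*$ can be chosen in the interior of
$L$ and to the left of $J'$. Then $b^{-1}$ and $s'sa$ are both juxtapositions of the list
\eqref{list_equation} in $L$. All the conjugations therefore take place in $G_L$.
\end{proof}

\appendix

\section{Higher dimensions}

Let $n\ge2$ and $r\ne n+1$. Let $M$ be $S^n$ or $\R^n$, and now let $G=\Diff^r_c(M)_0$. A {\em ball} is the
image of a closed round ball under an element of $G$. For a ball $B$, let $G_B$ consist of the
diffeomorphisms joined to the identity by an isotopy with compact support in the interior of $B$. This
group is perfect \cite{Mather,Thurston}.

By the disc theorem \cite{Palais}, $G$ acts transitively on balls. Moreover, if elements
$g_1,\dots,g_k\in G$ take disjoint balls $B_1,\dots,B_k$ to disjoint balls, then one element of $G$ agrees
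with $g_j$ on $B_j$ for every $j$. The same holds for $G_B$ and balls in the interior of $B$. Thus
Proposition~\ref{properties} holds for balls, with no condition on order. We define pieces, juxtapositions
and shifts as before, omitting all reference to order. Lemmas~\ref{juxtaposition_lemma}, \ref{telescope},
\ref{six_lemma} and \ref{padding_lemma} then hold with the same proofs.

\begin{lemma}\label{support_lemma}
If $M=S^n$, an element of $G$ supported in the interior of a ball $B$ lies in $G_B$. If $M=\R^n$, an element
of $G$ supported in an open half-space lies in $G_B$ for some ball $B$ in that half-space.
\end{lemma}
\begin{proof}
In $\R^n$, conjugate an isotopy by an element which fixes the support of the given diffeomorphism and pushes
the support of the isotopy into the half-space.

In $S^n$, fix a point outside $B$. The group $\textnormal{SO}(n+1)$ acts simply transitively on oriented
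orthonormal frames. So after composing with a loop of rotations, the isotopy fixes this point, with
derivative in the contractible group of upper triangular matrices with positive diagonal. It can then be
straightened, keeping its ends, to be the identity near the point. Now conjugate as before.
\end{proof}

\begin{theorem}[Sphere Theorem]\label{sphere_theorem}
For $n\ge2$, the groups $\Diff^r(S^n)_0$ and $\Diff^r_c(\R^n)_0$ have commutator width one.
\end{theorem}
\begin{proof}
Let $1\ne f\in G$. We carry out Steps 2 and 3 of the proof of Proposition~\ref{main_proposition}, with $C=1$,
$f_1=f$ and $k=1$. These steps need the following data:
\begin{enumerate}
\item disjoint balls $I_0$, $I_1=f(I_0)$, $J$ and $f(J)$, and a shift $t\in G_{I_0}$;
\item an element $a_0$ equal to $t$ on $I_0$ and to $f$ on $J$;
\item a ball $I^*$, disjoint from $I_1$ and containing $I_0$ and $J$, with $a_0\in G_{I^*}$;
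\item a ball $J^*$ disjoint from $J'$, with $v\in G_{J^*}$ for the element $v$ of \eqref{v_equation}.
\end{enumerate}

{\em The sphere.} The set of points moved by $f$ is open and nonempty, so there are $w,p$ with
$w,f(w),p,f(p)$ distinct. Take small balls $I_0$ and $J$ around $w$ and $p$. The disc theorem gives $a_0$ as in
(2) which is the identity near $I_1$. Take $I^*$ and $J^*$ to be the complements of open balls slightly larger
than $I_1$ and $J'$. Then (3) and (4) follow from Lemma~\ref{support_lemma}.

{\em Euclidean space.} Let $[m,m']$ be the smallest interval containing the first coordinates of the points in
the support of $f$. Choose $\epsilon>0$ so small that the half-space $H=\{x_1\ge m'-\epsilon\}$ and its image
$f(H)$ lie in $\{x_1>m+2\epsilon\}$. The hyperplanes $x_1=m$ and $x_1=m'$ are fixed pointwise, and there are
moved points arbitrarily close to each. So we can choose the balls in (1) with
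$$I_0\cup I_1\subset\{x_1<m+\epsilon\},\qquad J\cup f^{-1}(J)\subset\{x_1>m'-\epsilon/2\}.$$

Let $\kappa\in G$ be the identity on $\{x_1\ge m+2\epsilon\}$ and push the support of $f$ into
$\{x_1>m+\epsilon\}$. Then $a_1=\kappa f\kappa^{-1}$ equals $f$ on $H$. By Lemma~\ref{support_lemma},
$a_1\in G_{B_1}$ for a ball $B_1\subset\{x_1>m+\epsilon\}$, which we may enlarge to contain $J$. Put $a_0=ta_1$.
Then $a_0^{-1}f$ is the identity on $H$, so it lies in $G_{B_2}$ for a ball $B_2\subset\{x_1<m'-\epsilon/2\}$.

The balls $I_0,B_1,I_1$ are disjoint, and so are $B_2,f^{-1}(J),J$. By the disc theorem, any two of three
disjoint balls lie in a ball which misses the third. This gives $I^*\supset I_0\cup B_1$ and
$J^*\supset B_2\cup f^{-1}(J)$, and (4) follows from \eqref{v_equation}.

In both cases Steps 2 and 3 show that $f$ is conjugate to a commutator.
\end{proof}

\end{document}
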